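\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\snorm}[1]{\lVert#1\rVert}
\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\on}{\operatorname}
\newcommand{\one}{\mathbf{1}}

\title{Invertibility of arbitrarily shifted random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $N$ be an $n\times n$ matrix of independent random signs, and let $s_n$ denote the smallest singular value. We prove that for an absolute constant $c>0$,
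\[\inf_{M\in\mb{R}^{n\times n}}\mb{P}\big[s_n(M+N)\ge c/\sqrt n\big]\ge c.\]
For general bounded noise we also bound $\mb{P}[s_n(M+N)\le\epsilon/\sqrt n]$, uniformly in $M$, by a constant times the concentration function of the entries at scale $\epsilon$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

A central problem in smoothed analysis is to determine how far random noise moves an arbitrary matrix from the set of singular matrices. Let $M$ be a fixed real $n\times n$ matrix (the \emph{shift}), let $N$ be a random matrix (the \emph{noise}), and write $s_1\ge\dots\ge s_n$ for singular values. For standard Gaussian noise, Sankar, Spielman, and Teng \cite{SST06} proved that
\begin{equation}\label{eq:SST}
\mb{P}[s_n(M+N)\le\epsilon/\sqrt n]\le C\epsilon
\end{equation}
with no assumption on $M$. Tikhomirov \cite{Tik20} extended \eqref{eq:SST} to noise with independent rows whose three-dimensional marginals have bounded, polynomially decaying densities.

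For discrete noise, the known estimates restrict the shift. The method of Rudelson and Vershynin \cite{RV08} gives \eqref{eq:SST}, up to an additive term $e^{-cn}$, when $\snorm{M}=O(\sqrt n)$. This hypothesis was relaxed to $\snorm{M}_{\on{HS}}=O(n)$ by Livshyts, Tikhomirov, and Vershynin \cite{LTV21}, and to $M$ having $\Omega(n)$ singular values of size $O(\sqrt n)$ by Jain, Sah, and Sawhney \cite{JSS22b}. For random signs and $M=0$, sharp forms are now available \cite{HC26,Gon26}. Larger shifts were treated by Tao and Vu \cite{TV10} and by Jain \cite{Jai21}, with lower bounds on $s_n$ which deteriorate as $\snorm{M}$ grows. Arbitrary shifts are allowed in \cite{Tik16}, but only for rectangular matrices with aspect ratio bounded away from $1$.

Some loss relative to \eqref{eq:SST} is unavoidable (cf.~\cite{TV10,JSS22b}). If $N$ consists of random signs and $M=\on{diag}(-1,L,\dots,L)$, then with probability $1/2$ the corner entry of $M+N$ vanishes, and on this event $s_n(M+N)\to0$ as $L\to\infty$. The most one can ask of a shift-independent estimate is therefore that it hold with probability bounded away from zero. Does such an estimate exist? We refer to the survey \cite{Tik22} for background on the role of the shift. As far as we know, the question was open even with $n^{-1/2}$ replaced by $n^{-C}$.

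Our main result answers it, at the Gaussian scale. We call $N$ \emph{$K$-subgaussian noise} if its entries are independent real random variables with mean $0$, variance $1$, and $\mb{E}\exp(N_{ij}^2/K^2)\le2$. We write $\mc{L}(\xi,t)=\sup_z\mb{P}[\snorm{\xi-z}_2\le t]$ for the L\'evy concentration function.

\begin{theorem}\label{thm:main}
For every $K$ there are $c,C>0$ such that the following hold for all $n\ge1$, all $M\in\mb{R}^{n\times n}$, and all $n\times n$ $K$-subgaussian noise $N$.
\begin{enumerate}
\item[(i)] $\mb{P}[s_n(M+N)\ge c/\sqrt n]\ge c$.
\item[(ii)] If moreover $|N_{ij}|\le K$ for all $i,j$, then for every $\epsilon>0$,
\[\mb{P}[s_n(M+N)\le\epsilon/\sqrt n]\le C\max_{i,j}\mc{L}(N_{ij},\epsilon).\]
\end{enumerate}
\end{theorem}

\begin{remark}
The order $n^{-1/2}$ cannot be improved, already for $M=0$ \cite{RV08b}. If the entries of $N$ are uniform on $b\ge2$ equally spaced values, then (ii) gives the bound $C(\epsilon+1/b)$ with $C$ absolute. The construction above shows that the term $1/b$ is necessary. Thus $O(\log(1/\delta))$ random bits per entry recover the Gaussian guarantee \eqref{eq:SST} up to an error $\delta$, whatever the size and norm of $M$.
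\end{remark}

Along the way we obtain large deviation estimates for the number of small singular values.

\begin{theorem}\label{thm:corank}
Let $1\le k\le n$, and let $N$ be $n\times n$ $K$-subgaussian noise. There are $c,C>0$, depending only on $K$, such that the following hold.
\begin{enumerate}
\item[(i)] For every $M\in\mb{R}^{n\times n}$, we have $\mb{P}[s_{n-k+1}(M+N)\le k/(10\sqrt n)]\le Ce^{-ck^2}$.
\item[(ii)] If $N$ consists of random signs, there is $\epsilon_k>0$, depending only on $k$, such that for $0<\epsilon\le\epsilon_k$,
\[2^{-k^2}\le\sup_{M\in\mb{R}^{n\times n}}\mb{P}[s_{n-k+1}(M+N)\le\epsilon/\sqrt n]\le(Ck)^{2k}2^{-k^2}.\]
\end{enumerate}
\end{theorem}

For $M=0$, intermediate singular values were studied in \cite{Sza91,Wei17,Ngu18}, and the exact corank in \cite{JSS22a,Rud24,HKSS25}. In that case corank $k$ has probability $e^{-\Theta(kn)}$. Theorem~\ref{thm:corank} identifies the rate which survives an adversarial shift.

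Our proof does not give a good value of $c$ in Theorem~\ref{thm:main}(i). We expect the truth to be at least the probability of invertibility over $\mb{F}_2$.

\begin{conjecture}
For noise consisting of random signs,
\[\lim_{\epsilon\to0}\ \inf_{n,M}\ \mb{P}[s_n(M+N)\ge\epsilon/\sqrt n]\ge\prod_{j\ge1}(1-2^{-j}).\]
\end{conjecture}

The starting point of our argument is the work of Jain, Sah, and Sawhney \cite{JSS22a} on the corank of Bernoulli matrices. There, a $k$-dimensional kernel is treated as a single orthonormal frame, against which each row pays a factor exponentially small in $k$. The sharp factor comes from the restricted invertibility theorem of Gluskin and Olevskii \cite{GO11}. We apply the same principle to approximate kernels of all dimensions at once, even when only $s_n$ is at stake. Since no net is available for an arbitrary shift, we also use restricted invertibility on $M+N$ itself, to select the rows to be tested. We do this in averaged form, by \emph{volume sampling} \cite{DRVW06,AB13}. The selection biases the chosen rows, and the main new step, Lemma~\ref{lem:bias}, shows that the frame estimate pays for this bias.

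Two earlier arguments are close in spirit. Nguyen \cite{Ngu18} selected rows by restricted invertibility when $M=0$, and Tikhomirov \cite{Tik20} handled continuous noise by comparing distances to spans of different codimensions.

\subsection{Notation}
We write $[n]=\{1,\dots,n\}$, and use $\snorm{\cdot}_2$, $\snorm{\cdot}$, and $\snorm{\cdot}_{\on{HS}}$ for the Euclidean, operator, and Hilbert--Schmidt norms. The $a$th elementary symmetric polynomial is $e_a$; applied to a symmetric matrix, it is evaluated at the eigenvalues. The constants $c\in(0,1]$ and $C\ge1$ depend only on $K$ and may change from line to line.

Throughout, $A=M+N$, and $X_1,\dots,X_n$ are the rows of $A$, viewed as column vectors. For $J\subseteq[n]$, the matrix $A^J$ is $A$ with the rows in $J$ deleted, and $A^i=A^{\{i\}}$. The symbols $\mb{E}_i$ and $\mb{P}_i$ denote expectation and probability over $X_i$ with the other rows fixed.

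\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:corank}}\label{sec:proof}

\subsection{Preliminaries}\label{sub:prelims}

By Fubini's theorem, $A$ is almost surely invertible for Lebesgue almost every $M$. We assume that $M$ has this property, and remove the assumption in Section~\ref{sub:overview}.

\begin{definition}
For a matrix $B$ with $n$ columns and $0\le r\le n$, let
\[\Delta_r(B)=\sum_{|I|=n-r}\det(B_IB_I^T)=e_{n-r}(B^TB),\]
where $B_I$ is the submatrix formed by the rows in $I$. In particular $\Delta_n(B)=1$, and we set $\Delta_{n+1}(B)=0$. Define
\[\rho_r(B)=\frac{\Delta_{r+1}(B)}{\Delta_r(B)}\quad\text{when }\Delta_r(B)>0,\qquad\qquad\pi_r(J)=\frac{\Delta_r(A^J)}{\Delta_r(A)}.\]
We abbreviate $\pi_r(\{i\})$ to $\pi_r(i)$.
\end{definition}

Suppose that $r$ rows of $A$ are deleted at random, with probability proportional to the squared volume spanned by the remaining rows. Then $\pi_r(J)$ is the probability that every row in $J$ is deleted. The following facts are standard in the theory of volume sampling.

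\begin{lemma}\label{lem:identities}
Let $1\le k\le r\le n$, and let $\Pi_J$ be the orthogonal projection onto $\ker A^J$. Then
\begin{gather}
\sum_{|J|=k}\pi_r(J)=\binom rk,\label{eq:budget}\\
\sum_{|J|=k}\pi_k(J)\sum_{i\in J}\snorm{\Pi_JX_i}_2^2=\frac{n-k+1}{\rho_{k-1}(A)},\label{eq:distance}\\
k\rho_{k-1}(A)\ge\sum_{\ell=1}^{n-k+1}s_\ell(A)^{-2}.\label{eq:singular}
\end{gather}
\end{lemma}

\begin{proof}
Identity \eqref{eq:budget} counts the $k$-subsets of the $r$ deleted rows. For \eqref{eq:distance}, note that $\Delta_k(A^J)\snorm{\Pi_JX_i}_2^2$ is the Gram determinant of the rows in $J^c\cup\{i\}$. Every set of $n-k+1$ rows arises in this way exactly $n-k+1$ times.

Finally, put $y_\ell=s_\ell(A)^{-2}$, so that $\Delta_k(A)=\det(A)^2e_k(y)$. Then
\[ke_k(y)=\sum_{|J|=k-1}\prod_{j\in J}y_j\sum_{\ell\notin J}y_\ell\ge e_{k-1}(y)\sum_{\ell=1}^{n-k+1}y_\ell,\]
which is \eqref{eq:singular}.
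\end{proof}

Next we record the effect of adding a row. Let $B$ have $n$ columns and $\dim\ker B=k\ge1$. For $k\le r\le n$, let $P_r(B)$ be the average over $|I|=n-r$ of the orthogonal projection onto $\ker B_I$, with weights $\det(B_IB_I^T)/\Delta_r(B)$. Then
\[0\preceq P_r(B)\preceq I_n,\qquad\on{tr}P_r(B)=r.\]
We think of $P_r(B)$ as an $r$-dimensional approximate kernel of $B$.

\begin{lemma}\label{lem:row}
Let $B$ be as above, and let $B'$ be obtained by appending a row $x$ to $B$. For $k\le r\le n$,
\begin{equation}\label{eq:row}
\Delta_{r-1}(B')=\Delta_{r-1}(B)+\Delta_r(B)\,x^TP_r(B)x.
\end{equation}
Moreover, $\Delta_r(B')/\Delta_r(B)$ is nonincreasing in $r$ for $k\le r\le n$. Consequently, $\pi_r(J)$ is nondecreasing in $r$ for $|J|\le r\le n$.
\end{lemma}

\begin{proof}
To obtain \eqref{eq:row}, split the sum defining $\Delta_{r-1}(B')$ according to whether the new row is used, and apply the base-times-height formula.

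Let $\lambda=(\lambda_1,\dots,\lambda_n)$ be the eigenvalues of $B^TB$, and let $x_\ell$ be the coordinates of $x$ in a corresponding orthonormal eigenbasis. Write $\lambda^{(\ell)}$ for $\lambda$ with its $\ell$th entry removed. For $a=n-r\in[1,n-k]$, the matrix determinant lemma gives
\[\frac{\Delta_r(B')}{\Delta_r(B)}=1+\sum_{\ell}x_\ell^2\,\frac{e_{a-1}(\lambda^{(\ell)})}{e_a(\lambda)}=1+\sum_\ell\frac{x_\ell^2}{\lambda_\ell+e_a(\lambda^{(\ell)})/e_{a-1}(\lambda^{(\ell)})}.\]
Here $e_{a-1}(\lambda^{(\ell)})>0$, since $\lambda^{(\ell)}$ has at least $n-k-1$ positive entries. By Newton's inequalities, $e_a/e_{a-1}$ is nonincreasing in $a$. Hence the displayed ratio is nonincreasing in $r$, and at $r=n$ it equals $1$. The last claim follows by adding the rows of $J$ to $A^J$ one at a time.
\end{proof}

We use three published inequalities. The first is the Hanson--Wright inequality \cite[Theorem~1.1]{RV13}, which we state together with the usual Hoeffding bound. If $Z$ is a row of $N$, $y\in\mb{R}^n$, and $Q\in\mb{R}^{n\times n}$, then
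\begin{equation}\label{eq:HW}
\begin{split}
\mb{P}[|\langle y,Z\rangle|\ge t]&\le2\exp(-ct^2/\snorm{y}_2^2),\\
\mb{P}[|Z^TQZ-\mb{E}Z^TQZ|\ge t]&\le2\exp\big(-c\min(t^2/\snorm{Q}_{\on{HS}}^2,\ t/\snorm{Q})\big).
\end{split}
\end{equation}

\begin{lemma}[{\cite[Corollary~1.4]{RV15}}]\label{lem:RV}
Let $\xi_1,\dots,\xi_m$ be independent real random variables with $\mc{L}(\xi_\ell,\epsilon)\le q$. For every unit vector $u$, we have $\mc{L}(\sum_\ell u_\ell\xi_\ell,\epsilon)\le Cq$, with $C$ absolute.
\end{lemma}

\begin{lemma}[{\cite[Lemma~2.5]{JSS22a}}]\label{lem:JSS}
For every $k\ge1$ there is $\theta_k>0$ such that the following holds. If $V$ is an $n\times k$ matrix with orthonormal columns and $x$ is uniform on $\{0,1\}^n$, then $\mc{L}(V^Tx,\theta_k)\le2^{-k}$.
\end{lemma}

We also need a version of Lemma~\ref{lem:JSS} for approximate kernels, in which we give up the sharp base.

\begin{lemma}\label{lem:frame}
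Let $X=\mu+Z$, where $\mu\in\mb{R}^n$ is fixed and $Z$ is a row of $N$. Let $P$ be a fixed symmetric matrix with $0\preceq P\preceq I_n$ and $\on{tr}P=r\ge1$. Put $S=\mb{E}[X^TPX]=\mu^TP\mu+r$. Then
\[\mb{P}[X^TPX<S/4]\le4e^{-cr}\qquad\text{and}\qquad\mb{P}[X^TPX\ge1/2]\ge c.\]
\end{lemma}

\begin{proof}
For $I\subseteq[n]$, let $Z_I$ be $Z$ with the coordinates outside $I$ set to zero. Put
\[F_I=2\mu^TPZ_I,\qquad G_{I,I'}=Z_I^TPZ_{I'}-\mb{E}[Z_I^TPZ_{I'}].\]
We have $\snorm{P\mu}_2^2\le S$, $\snorm{P}_{\on{HS}}^2\le r\le S$, and $\snorm{P}\le1$. Hence \eqref{eq:HW} gives, for $0<\eta\le1$,
\begin{equation}\label{eq:pieces}
\mb{P}[|F_I|\ge\eta S]\le2e^{-c\eta^2r},\qquad\mb{P}[|G_{I,I'}|\ge\eta S]\le2e^{-c\eta^2r}.
\end{equation}
Since $X^TPX-S=F_{[n]}+G_{[n],[n]}$, the first claim follows with $\eta=3/8$. The same decomposition gives $\on{Var}(X^TPX)\le CS\le CS^2$. The second claim then follows from the Paley--Zygmund inequality, as $S\ge1$.
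\end{proof}

\subsection{Overview of the proof}\label{sub:overview}

We now deduce both theorems from Propositions~\ref{prop:many}, \ref{prop:descent}, and \ref{prop:one}, which are stated and proved in the remaining subsections. Each lower bound on a singular value is obtained with room to spare. Since $|s_\ell(M+N)-s_\ell(M'+N)|\le\snorm{M-M'}$, the results then extend from almost every shift to every shift.

\begin{proof}[Proof of Theorem~\ref{thm:corank}]
Proposition~\ref{prop:many} says the following. Suppose that $\mb{P}[\snorm{V^TX_i}_2\le t]\le q$ for every $i$ and every $n\times k$ matrix $V$ with orthonormal columns. Then, for $1\le a\le k$ and $0<\delta\le1$,
\begin{equation}\label{eq:many}
\mb{P}\bigg[\rho_{k-1}(A)\ge\frac{2n}{(k-a+1)t^2}\bigg]\le(C/\delta)^{2k}q^{(1-\delta)a}.
\end{equation}

For (i), Lemma~\ref{lem:frame} with $P=VV^T$ allows $t^2=k/5$ and $q=\min(1,4e^{-ck})$. Taking $a=\lceil k/2\rceil$ and $\delta=1/2$, we find that for all $1\le k\le n$,
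\begin{equation}\label{eq:tight}
\mb{P}[\rho_{k-1}(A)\ge20n/k^2]\le Ce^{-ck^2}.
\end{equation}
Apply this with $k'=\lceil k/2\rceil$ in place of $k$. Outside an event of probability $Ce^{-ck^2}$, \eqref{eq:singular} gives
\[\frac k2\,s_{n-k+1}(A)^{-2}\le\sum_{\ell=n-k+1}^{n-k'+1}s_\ell(A)^{-2}\le k'\rho_{k'-1}(A)\le\frac{40n}{k}.\]
Thus $s_{n-k+1}(A)\ge k/\sqrt{80n}$, which proves (i).

For the upper bound in (ii), Lemma~\ref{lem:JSS} allows $t=\theta_k$ and $q=2^{-k}$. If $s_{n-k+1}(A)\le\theta_k/\sqrt{2kn}$, then $\rho_{k-1}(A)\ge2n/\theta_k^2$ by \eqref{eq:singular}. By \eqref{eq:many} with $a=k$ and $\delta=1/k$, this has probability at most $(Ck)^{2k}2^{-k(k-1)}$. We may therefore take $\epsilon_k=\theta_k/(2\sqrt k)$.

For the lower bound, let $M$ be block diagonal, with a $k\times k$ block of entries $-1$ followed by $LI_{n-k}$, where $L>n$. With probability $2^{-k^2}$ we have
\[A=\begin{pmatrix}0&Y\\Y'&D\end{pmatrix},\qquad\snorm{Y},\snorm{Y'}\le n,\qquad\snorm{D^{-1}}\le\frac1{L-n}.\]
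Testing $A$ on the $k$-dimensional space of vectors $(v,-D^{-1}Y'v)$ gives $s_{n-k+1}(A)\le n^2/(L-n)$. This is at most $\epsilon/\sqrt n$ for large $L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \eqref{eq:singular}, $s_n(A)^{-2}\le\rho_0(A)$, so it suffices to bound $\rho_0(A)$.

For (i), \eqref{eq:tight} provides $j_0=j_0(K)$ such that $\mb{P}[\rho_{j_0}(A)\le20n]\ge1/2$ whenever $n>j_0$. If $n\le j_0$, we use instead that $\rho_n(A)=0$. Proposition~\ref{prop:descent} shows that if $\rho_j(A)=O(n)$ with probability $\Omega(1)$, then the same holds for $\rho_{j-1}(A)$, with constants independent of $n$ and $M$. After at most $j_0$ applications we obtain $\mb{P}[\rho_0(A)\le Cn]\ge c$.

For (ii), Proposition~\ref{prop:one} applied with $2\epsilon$ gives
\[\mb{P}[s_n(A)\le2\epsilon/\sqrt n]\le C\max_{i,j}\mc{L}(N_{ij},2\epsilon)\le2C\max_{i,j}\mc{L}(N_{ij},\epsilon).\qedhere\]
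\end{proof}

\subsection{The bias of volume sampling}\label{sub:bias}

In view of \eqref{eq:distance}, we would like to show that a deleted row is usually far from the span of the remaining rows. The obstacle is that $\pi_r(J)$ depends on the rows in $J$, and favors precisely those outcomes in which they are close to that span. We therefore replace it by a weight which ignores one row.

For $i\in J$ and $|J|\le r\le n$, define
\[\bar\pi_{i,r}(J)=\frac{\Delta_r(A^J)}{\mb{E}_i[\Delta_r(A)]},\qquad\mc{S}_{i,r}=\Big\{X_i^TP_r(A^i)X_i<\tfrac14\mb{E}_i\big[X_i^TP_r(A^i)X_i\big]\Big\}.\]
The weight $\bar\pi_{i,r}(J)$ does not depend on $X_i$. By Jensen's inequality and Lemma~\ref{lem:frame}, respectively,
\begin{equation}\label{eq:jensen}
\bar\pi_{i,r}(J)\le\mb{E}_i[\pi_r(J)],\qquad\mb{P}_i[\mc{S}_{i,r}]\le4e^{-cr}.
\end{equation}

\begin{lemma}\label{lem:bias}
If $i\in J$ and $|J|\le j\le n$, then
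\[\pi_j(J)\le4\bar\pi_{i,j}(J)+4\sum_{r=j+1}^n\one[\mc{S}_{i,r}]\,\bar\pi_{i,r}(J).\]
\end{lemma}

\begin{proof}
Let $r\ge j$ be the least index with $\Delta_r(A)\ge\frac14\mb{E}_i[\Delta_r(A)]$. It exists because $\Delta_n(A)=1$. By Lemma~\ref{lem:row},
\[\pi_j(J)\le\pi_r(J)\le4\bar\pi_{i,r}(J).\]
If $r>j$, then $\Delta_{r-1}(A)<\frac14\mb{E}_i[\Delta_{r-1}(A)]$. Expand both sides using \eqref{eq:row} with $B=A^i$. As $\Delta_{r-1}(A^i)\ge0$, the event $\mc{S}_{i,r}$ must hold.
\end{proof}

Thus a row is overweighted only if it is unusually close to orthogonal to an approximate kernel of some dimension $r$. This costs $e^{-cr}$, whereas by \eqref{eq:budget} the total weight at level $r$ is only polynomial in $r$. We will often use the case $|J|=1$. Writing $\bar\pi_{i,r}=\bar\pi_{i,r}(\{i\})$, \eqref{eq:budget} and \eqref{eq:jensen} give
\begin{equation}\label{eq:total}
\sum_{i=1}^n\mb{E}[\bar\pi_{i,r}]\le r.
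\end{equation}

\subsection{Many small singular values}\label{sub:many}

\begin{proposition}\label{prop:many}
Let $1\le a\le k\le n$, $t>0$, and $\delta,q\in(0,1]$. Suppose that $\mb{P}[\snorm{V^TX_i}_2\le t]\le q$ for every $i$ and every $n\times k$ matrix $V$ with orthonormal columns. Then \eqref{eq:many} holds.
\end{proposition}

\begin{proof}
For $|J|=k$ and $i\in J$, let $\mc{N}_{J,i}$ be the event that $\snorm{\Pi_JX_i}_2\le t$. It depends only on $X_i$ and $A^J$, and $\mb{P}_i[\mc{N}_{J,i}]\le q$. For $0\le b\le a$ and $k\le r\le n$, put
\[\Phi_b(r)=\sum_{|J|=k}\ \sum_{\substack{I\subseteq J\\|I|=a}}\mb{E}\bigg[\pi_r(J)\prod_{i\in I_b}\one[\mc{N}_{J,i}]\bigg],\]
where $I_b$ consists of the $b$ smallest elements of $I$.

If $\mc{N}_{J,i}$ holds for fewer than $a$ indices $i\in J$, then $\sum_{i\in J}\snorm{\Pi_JX_i}_2^2>(k-a+1)t^2$. On the event in \eqref{eq:many}, identity \eqref{eq:distance} shows that such sets $J$ have total $\pi_k$-weight at most $1/2$. The total weight of all $k$-sets is $1$, so the probability in \eqref{eq:many} is at most $2\Phi_a(k)$.

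We remove the indicators one at a time. Let $b\ge1$. In each term of $\Phi_b(r)$, apply Lemma~\ref{lem:bias} with $i$ the largest element of $I_b$, and integrate over $X_i$. The other indicators do not depend on $X_i$, so \eqref{eq:jensen} yields
\[\Phi_b(r)\le4q\,\Phi_{b-1}(r)+4\sum_{r'>r}\min(q,4e^{-cr'})\,\Phi_{b-1}(r').\]
Put $\lambda=c\delta/2\le1$, so that $\min(q,4e^{-cr'})\le4q^{1-\delta}e^{-2\lambda r'}$. By \eqref{eq:budget},
\[\Phi_0(r)=\binom ka\binom rk\le2^k\frac{r^k}{k!}\le(2/\lambda)^ke^{\lambda r}.\]
Since $\sum_{r'\ge1}e^{-\lambda r'}\le1/\lambda$, induction on $b$ gives
\[\Phi_b(r)\le(2/\lambda)^k\big(20q^{1-\delta}/\lambda\big)^be^{\lambda r}.\]
Taking $b=a$ and $r=k$ completes the proof.
\end{proof}

\subsection{Removing one small singular value}\label{sub:descent}

The next proposition shows that resampling a well-chosen row eliminates one small singular value with probability bounded away from zero.

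\begin{proposition}\label{prop:descent}
Let $j\ge1$, $\alpha\in(0,1)$, and $L\ge1$. There are $\alpha'\in(0,1)$ and $L'\ge1$, depending only on $j,\alpha,L,K$, such that for all $n\ge j$,
\[\mb{P}[\rho_j(A)\le Ln]\ge\alpha\quad\Longrightarrow\quad\mb{P}[\rho_{j-1}(A)\le L'n]\ge\alpha'.\]
\end{proposition}

\begin{proof}
Put $Y_{i,r}=1/\pi_r(i)$, so that $\bar\pi_{i,r}=1/\mb{E}_i[Y_{i,r}]$. By Lemma~\ref{lem:row}, $\bar\pi_{i,r}$ is nondecreasing in $r$, and
\begin{equation}\label{eq:Y}
Y_{i,j}=1+\rho_j(A^i)\,X_i^TP_{j+1}(A^i)X_i.
\end{equation}
When $j=n$, the second term is to be read as zero.

\medskip\noindent\textbf{Step 1: Finding rows to resample.}
Let $T=4(j+1)L$, and let
\[\mc{F}_i=\{Y_{i,j}\le Tn\text{ and }\rho_j(A^i)\le Tn\}.\]
We have $\sum_i\pi_j(i)=j$, $\sum_i\pi_j(i)Y_{i,j}=n$, and
\[\sum_i\pi_j(i)\rho_j(A^i)=\sum_i\frac{\Delta_{j+1}(A^i)}{\Delta_j(A)}=(j+1)\rho_j(A).\]
So whenever $\rho_j(A)\le Ln$, Markov's inequality gives $\sum_i\pi_j(i)\one[\mc{F}_i]\ge j-1/T-1/4\ge1/2$. Taking expectations and applying Lemma~\ref{lem:bias},
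\begin{equation}\label{eq:step1}
\frac\alpha2\le4\sum_i\mb{E}\bigg[\bar\pi_{i,j}\,\mb{P}_i[\mc{F}_i]+\sum_{r>j}\bar\pi_{i,r}\,\mb{P}_i[\mc{F}_i\cap\mc{S}_{i,r}]\bigg].
\end{equation}
By \eqref{eq:jensen} and \eqref{eq:total}, there is $R=R(j,\alpha,K)\ge j$ such that the terms with $r>R$ contribute at most $\alpha/8$ to the right-hand side.

Let $\delta=\alpha/(32R^2)$ and $\mc{H}_i=\{\mb{P}_i[\mc{F}_i]>\delta\}$. This event depends only on $A^i$. By \eqref{eq:total}, the terms of \eqref{eq:step1} with $j\le r\le R$ contribute at most $4\delta R^2=\alpha/8$ on the complements of the events $\mc{H}_i$. With $R'=\min(R,n)$, we conclude that
\begin{equation}\label{eq:mass}
\sum_i\mb{E}\big[\bar\pi_{i,R'}\one[\mc{H}_i]\big]\ge\frac{\alpha}{16R}.
\end{equation}

\medskip\noindent\textbf{Step 2: Resampling.}
Fix $A^i$ for which $\mc{H}_i$ holds. We first claim that
\begin{equation}\label{eq:mean}
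\mb{E}_i[Y_{i,j}]\le T'n,\qquad\text{where }T'=T\big(2+3(j+1)/\delta\big).
\end{equation}
This is clear if $j=n$. Otherwise, write $X_i=\mu+Z$ with $\mu=\mb{E}X_i$, and let $P=P_{j+1}(A^i)$. By Markov's inequality, $\mb{P}_i[Z^TPZ>(j+1)/\delta]\le\delta<\mb{P}_i[\mc{F}_i]$. So some outcome of $X_i$ satisfies both $\mc{F}_i$ and $Z^TPZ\le(j+1)/\delta$. For this outcome, \eqref{eq:Y} and $\mu^TP\mu\le2X_i^TPX_i+2Z^TPZ$ give
\[\mb{E}_i[Y_{i,j}]=1+\rho_j(A^i)(\mu^TP\mu+j+1)\le2Y_{i,j}+3\rho_j(A^i)(j+1)/\delta\le T'n.\]

Now sample $X_i$ afresh. By Lemma~\ref{lem:frame}, there is $c_1=c_1(K)>0$ with $\mb{P}_i[X_i^TP_j(A^i)X_i\ge1/2]\ge c_1$. Applying Markov's inequality twice, we see that with $\mb{P}_i$-probability at least $c_1/2$,
\[X_i^TP_j(A^i)X_i\ge\frac12,\qquad Y_{i,j}\le\frac{4T'n}{c_1},\qquad\pi_{R'}(i)\ge\frac{c_1}{4}\,\bar\pi_{i,R'}.\]
In that case \eqref{eq:row} gives $\Delta_{j-1}(A)\ge\Delta_j(A^i)/2$, and hence
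\[\rho_{j-1}(A)\le2Y_{i,j}\le L'n,\qquad\text{where }L'=8T'/c_1.\]
Writing $\mc{G}=\{\rho_{j-1}(A)\le L'n\}$, we have shown that
\[\mb{E}_i\big[\pi_{R'}(i)\one[\mc{G}]\big]\ge\frac{c_1^2}{8}\,\bar\pi_{i,R'}\one[\mc{H}_i].\]
Sum over $i$ and take expectations. Since $\sum_i\pi_{R'}(i)=R'\le R$, it follows from \eqref{eq:mass} that $\mb{P}[\mc{G}]\ge c_1^2\alpha/(128R^2)$.
\end{proof}

\subsection{Small ball probabilities}\label{sub:small-ball}

In this subsection we assume that $|N_{ij}|\le K$, we fix $\epsilon>0$, and we put $q=\max_{i,j}\mc{L}(N_{ij},\epsilon)$. To obtain a bound which is linear in $q$, we show that the event in Lemma~\ref{lem:frame} is nearly independent of any one-dimensional small ball event.

\begin{lemma}\label{lem:joint}
In the setting of Lemma~\ref{lem:frame}, let $u$ be a fixed unit vector. Put $\mc{U}=\{|\langle X,u\rangle|\le2\epsilon\}$ and $\mc{S}=\{X^TPX<S/4\}$. Then
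\[\mb{P}[\mc{U}]\le Cq\qquad\text{and}\qquad\mb{P}[\mc{U}\cap\mc{S}]\le Cqe^{-cr}.\]
\end{lemma}

\begin{proof}
If $I\subseteq[n]$ satisfies $\snorm{u_I}_2\ge1/3$, then Lemma~\ref{lem:RV} gives $\mc{L}(\langle Z_I,u_I\rangle,2\epsilon)\le Cq$. Hence
\begin{equation}\label{eq:block}
\mb{P}[\mc{U}\cap\mc{E}]\le Cq\,\mb{P}[\mc{E}]\qquad\text{for every event $\mc{E}$ determined by }Z_{I^c}.
\end{equation}
Taking $I=[n]$ proves the first claim, and also the second when $r\le100K^2$. Suppose that $r>100K^2$. We use the notation of \eqref{eq:pieces}, and note that $|X^TPX-S|>3S/4$ on $\mc{S}$.

\medskip\noindent\textbf{Case I: $|u_\ell|\le1/3$ for every $\ell$.}
We can greedily partition $[n]$ into sets $I_1,I_2,I_3$ with $\snorm{u_{I_a}}_2^2\ge1/4$ for each $a$. Then
\[X^TPX-S=\sum_{a=1}^3F_{I_a}+\sum_{a,b=1}^3G_{I_a,I_b}.\]
On $\mc{S}$, one of these twelve terms is at least $S/16$ in absolute value. Each term is independent of the coordinates in at least one of the three sets. The claim follows from \eqref{eq:block} and \eqref{eq:pieces}.

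\medskip\noindent\textbf{Case II: $|u_\ell|>1/3$ for some $\ell$.}
Let $I=[n]\setminus\{\ell\}$. Since $|Z_\ell|\le K$ and $\snorm{P\mu}_2\le\sqrt S$,
\[|X^TPX-S|\le|F_I|+|G_{I,I}|+2K|(PZ_I)_\ell|+2K\sqrt S+K^2.\]
The last two terms add up to at most $S/4$. So on $\mc{S}$, one of the first three is at least $S/6$. This event is determined by $Z_I$. It has probability at most $Ce^{-cr}$, by \eqref{eq:pieces}, \eqref{eq:HW}, and the fact that the rows of $P$ have norm at most $1$. We conclude by applying \eqref{eq:block} to the set $\{\ell\}$.
\end{proof}

\begin{proposition}\label{prop:one}
We have $\mb{P}[\rho_0(A)\ge n/\epsilon^2]\le Cq$.
\end{proposition}

\begin{proof}
Let $u_i$ be a unit vector spanning $\ker A^i$, chosen as a function of $A^i$, and let $\mc{U}_i=\{|\langle X_i,u_i\rangle|\le2\epsilon\}$. If $\rho_0(A)\ge n/\epsilon^2$, then \eqref{eq:distance} with $k=1$ gives $\sum_i\pi_1(i)\langle X_i,u_i\rangle^2\le\epsilon^2$. Since $\sum_i\pi_1(i)=1$, this implies $\sum_i\pi_1(i)\one[\mc{U}_i]\ge3/4$. Therefore, by Lemma~\ref{lem:bias}, Lemma~\ref{lem:joint}, and \eqref{eq:total},
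\begin{align*}
\mb{P}[\rho_0(A)\ge n/\epsilon^2]&\le\frac43\sum_i\mb{E}\big[\pi_1(i)\one[\mc{U}_i]\big]\\
&\le\frac{16}3\sum_i\mb{E}\bigg[\bar\pi_{i,1}\,\mb{P}_i[\mc{U}_i]+\sum_{r\ge2}\bar\pi_{i,r}\,\mb{P}_i[\mc{U}_i\cap\mc{S}_{i,r}]\bigg]\\
&\le Cq\Big(1+\sum_{r\ge2}re^{-cr}\Big)\le Cq.\qedhere
\end{align*}
\end{proof}

\end{document}
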